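\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,xcolor}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{eg}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\renewcommand\emph[1]{\textcolor{blue}{\textit{#1}}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\fl}[1]{\mathrm{Fl}_{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sP}{\#\mathrm{P}}
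\newcommand{\pr}[1]{\langle #1\rangle}

\title{Schubert positivity in $\#\mathrm{P}$ for all standard tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a counting rule, verifiable in polynomial time, for the Schubert cycle expansion of every irreducible component of every type $A$ Springer fiber. This extends the theorem of Spink--Tewari from Richardson tableaux to all standard tableaux, and shows that the coefficients in Springer's question are $\#\mathrm{P}$-complete.
\end{abstract}

\maketitle

Let $B\subset\GL_n$ be the group of invertible upper triangular matrices, and let $\fl{n}=\GL_n/B$ be the variety of complete flags in $\CC^n$. This paper compares two families of cycles in $\fl{n}$.
\begin{enumerate}
\item The \emph{Schubert varieties} $X^u=\overline{BuB/B}$, for $u\in S_n$, give a basis of $H_\bullet(\fl{n})$.
\item The \emph{Springer fiber} of a nilpotent matrix $N$ of Jordan type $\lambda$ is the variety of flags preserved by $N$. Its irreducible components $\mc B_T$ are indexed by the standard Young tableaux $T$ of shape $\lambda$ \cite{Spa}.
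\end{enumerate}
The coefficients in the expansion
$$[\mc B_T]=\sum_{u\in S_n}h_{T,u}\,[X^u]$$
are nonnegative integers, and Springer \cite[Problem 4]{Spr} asked for their values. G\"uemes \cite{Gu} found a rule for hook shapes. Spink--Tewari \cite{ST1} found one for the Richardson tableaux of Karp--Precup \cite{KP}, for which $\mc B_T$ is a Richardson variety. They later settled two-row shapes \cite{ST2}, proving conjectures of Sabando-Alvarez--Precup \cite{SP}, and restated the general problem as \cite[Question 1.5(2)]{ST2}.

For Richardson tableaux the $h_{T,u}$ are Schubert structure constants. All such constants now have nonnegative formulas \cite{Lam,ST3}, and Hodges--Yin \cite{HY} have shown that they lie in $\sP$. This means that they count objects of polynomial size which can be recognized in polynomial time, and it is the accepted formal sense of ``combinatorial interpretation'' \cite{Pak}. These results concern Richardson varieties, so they do not apply to a general $\mc B_T$. We prove that Springer's question has an answer in this strict sense, with no hypothesis on $T$.

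\begin{thm}\label{th:main}
The function $(T,u)\mapsto h_{T,u}$, defined on all standard Young tableaux $T$ with $n$ boxes and all $u\in S_n$, belongs to $\sP$. It is $\sP$-complete under polynomial-time Turing reductions.
\end{thm}

The substance of the theorem is membership in $\sP$, and the objects being counted are listed in Theorem~\ref{th:rule}. Hardness holds already for hooks, and follows quickly from the known hardness of Littlewood--Richardson coefficients \cite{LM}.

Our strategy has three steps.
\begin{enumerate}
\item We apply the pencil $1-tN$ to the standard flag. This turns the flags counted by $h_{T,u}$ into the solutions of a system of Bethe-type equations in the roots of certain minors.
\item We count the solutions using valuations. The answer is a determinant-weighted sum of coefficients of theta functions in a scattering diagram.
\item Such a sum is not yet a combinatorial interpretation, because a scattering diagram is built by cancelling errors order by order and may have exponentially many walls. We show that each term of a wall function has a short certificate, which can be checked without constructing the diagram.
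\end{enumerate}

Several ideas are borrowed. The passage from nilpotent matrices to pencils is that of Mirkovi\'c--Vybornov \cite{MV}. The orders of vanishing that we attach to $T$ are Kamnitzer's data for Mirkovi\'c--Vilonen cycles \cite{Kam}, related to tableaux by Dranowski \cite{Dr}, and our coordinates on a nilpotent orbit are the monopole coordinates of \cite{FKMM}. That scattering diagrams count rational curves is the theme of Gross--Pandharipande--Siebert \cite{GPS} and Keel--Yu \cite{KY}. Computing a degree as a sum of lattice indices goes back to Sturmfels--Tevelev \cite{StT}, and ramification indices are also the weights in \cite{HY}. In the third step we combine the backward flows of \cite{KS,AB} and the perturbation argument of \cite[Appendix C]{GHKK} with the tight gradings of Burcroff--Lee--Mou \cite{BLM}.

\smallskip
\noindent\textbf{Outline:}
Section~\ref{sec:background} recalls what we need about minors and scattering diagrams. Sections~\ref{sec:equations}, \ref{sec:trees} and~\ref{sec:rule} carry out the three steps above. Section~\ref{sec:hooks} proves hardness, and Section~\ref{sec:ends} records some consequences and remaining questions.

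\section{Combinatorial background}\label{sec:background}

We write $[n]=\{1,\dots,n\}$ and $v[r]=\{v(1),\dots,v(r)\}$. The longest element of $S_n$ is $w_\circ$, and permutations are identified with their matrices.

\subsection{Tableaux and Springer fibers}
Let $T$ be standard of shape $\lambda\vdash n$. Let $\mu^{(j)}_1\le\dots\le\mu^{(j)}_j$ be the row lengths of the subtableau with entries at most $j$, padded with zeros. They interlace:
$$\mu^{(j)}_i\le\mu^{(j-1)}_i\le\mu^{(j)}_{i+1}.$$
Let $\mc B_T^\circ$ be the set of flags $F_\bullet$ preserved by $N$ such that $N|_{F_j}$ has Jordan blocks of sizes $\mu^{(j)}$ for all $j$, and let $\mc B_T$ be its closure. The labeling in \cite{KP,ST1} differs from ours by evacuation, which does not affect Theorem~\ref{th:main}.

Let $V_T$ be the set of strictly upper triangular matrices whose top left $j\times j$ corner has Jordan type $\mu^{(j)}$ for all $j$. It is stable under conjugation by $B$. Put $d(\lambda)=\sum_i(i-1)\lambda_i$. By \cite{Spa}, $\mc B_T^\circ$ and $V_T$ are irreducible, of dimensions $d(\lambda)$ and $\binom n2-d(\lambda)$. The conjugacy class $\mc O_\lambda$ of $N$ has dimension $2\dim V_T$.

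\subsection{Flag minors}
For $I\subset[n]$, the \emph{flag minor} $\Delta_I(g)$ uses rows $1,\dots,|I|$ and columns $I$. It is invariant under left multiplication by the lower unitriangular group $\mc U^-$. Let $y_i(a)\in\mc U^-$ have the single off-diagonal entry $a$ in position $(i+1,i)$.

Given a reduced word $(i_1,i_2,\dots)$ for $w_\circ$, put $v_k=s_{i_1}\cdots s_{i_k}$ and $I_k=v_k[i_k]$. The $\Delta_{I_k}$ and the $\Delta_{[r]}$ are the \emph{chamber minors} of the word.

\begin{fact}[\cite{BFZ,FZ}]\label{fact:minors}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The chamber minors are algebraically independent, and every flag minor is a subtraction-free rational expression in them.
\item Every flag minor is a Laurent polynomial with nonnegative integer coefficients in the minors $\Delta_{[a,b]}$ of intervals. Nonzero values of the latter determine a unique upper triangular matrix. It is the path matrix of a planar network of size $O(n^2)$ whose weights are Laurent monomials in these values.
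\item If $gv_kB=L_kB$ with $L_k\in\mc U^-$ for all $k\le\ell$, then $L_k=L_{k-1}y_{i_k}(a_k)$, where
\begin{equation}\label{eq:ansatz}
a_k=\frac{\Delta_{v_k[i_k-1]}(g)\,\Delta_{v_k[i_k+1]}(g)}{\Delta_{v_{k-1}[i_k]}(g)\,\Delta_{v_k[i_k]}(g)}.
\end{equation}
\item For nonzero $a_k$, the product $y_{i_1}(a_1)\cdots y_{i_\ell}(a_\ell)$ lies in $Bv_\ell B$ and determines the $a_k$.
\end{enumerate}
\end{fact}

\subsection{Scattering diagrams}\label{sub:scat}
Let $M$ be a lattice with basis $e_1,\dots,e_\ell$, and let $K\subset[\ell]$. Fix a unimodular bilinear form on $M$ such that
\begin{equation}\label{eq:skew}
\pr{e_k,m}=-\pr{m,e_k}\qquad(k\in K,\ m\in M).
\end{equation}
Let $M^+$ be the set of nonzero combinations of the $e_k$, $k\in K$, with nonnegative integer coefficients. The \emph{degree} of such a combination is the sum of its coefficients.

We first record how general position propagates. Let $\Gamma_0\subset\Gamma$ be $\QQ$-vector spaces. For a point $x\in M\otimes\Gamma$ and a line $\Lambda=x+\Gamma m$, put
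$$\Ann(x)=\{\gamma\in M\otimes\QQ:\pr{\gamma,x}\in\Gamma_0\},\qquad \Ann(\Lambda)=\{\gamma\in\Ann(x):\pr{\gamma,m}=0\}.$$
The second space does not depend on the choice of $x\in\Lambda$. We call $x$ \emph{general} if $\Ann(x)=0$. We call $\Lambda$ \emph{free} if $\Ann(\Lambda)=0$, and \emph{regular} if $m\in M^+$ and $\Ann(\Lambda)=\QQ m$.

\begin{lem}\label{le:general}
Let $\Lambda$ be free or regular with direction $m$, and let $x\in\Lambda$. Suppose that $\gamma\in\Ann(x)\cap M^+$ is not in $\Ann(\Lambda)$. Then $\pr{\gamma,m}\ne0$ and $\Ann(x)=\Ann(\Lambda)\oplus\QQ\gamma$. Every line through $x$ with direction in $\Ann(x)\cap M^+$ is regular. If $\Lambda$ is free, so is every line through $x$ with direction in $m+\QQ\gamma$.
\end{lem}
\begin{proof}
The space $\Ann(\Lambda)$ is the kernel of $\pr{\cdot,m}$ on $\Ann(x)$, which gives the first claims. In the free case $\Ann(x)=\QQ\gamma$, and the rest follows from $\pr{\gamma,\gamma}=0$. In the regular case $\Ann(x)$ is a plane on which the form is skew and nondegenerate, so each nonzero vector in it spans its own orthogonal.
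\end{proof}

Now take $\Gamma=\RR$, and work modulo monomials $z^\gamma$ of degree above a fixed bound. A \emph{wall} with direction $\delta$, where $\delta\in M^+$ is primitive, is a codimension one polyhedron in a hyperplane $\pr{\delta,x}=\text{constant}$. It carries a series $f$ in $z^\delta$ with constant term $1$ and coefficients in a $\QQ$-algebra. Crossing it as $\pr{\delta,x}$ decreases acts by $z^m\mapsto z^mf^{\pr{\delta,m}}$. A finite set of walls is \emph{consistent} if every generic loop acts trivially.

We always start from \emph{initial walls} that are entire hyperplanes, and we let $\Gamma_0$ be the $\QQ$-span of their constants. Their \emph{completion} is the consistent diagram obtained by adding walls, none of which contains a ray in its own direction $\delta$. It exists, is unique up to equivalence, and is cut out by rational linear forms with constants in $\Gamma_0$; see \cite[Theorem 1.21, Appendix C]{GHKK} and \cite[\S2]{Man}. The same notions apply inside a \emph{nondegenerate plane}, by which we mean the span of $\gamma,\gamma'\in M^+$ with $\pr{\gamma,\gamma'}\neq0$.

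A \emph{broken line} for $P\in M$ ending at a general point $Q$ is a piecewise linear path whose segments carry monomials $cz^m$ and have velocity $-m$. The first segment is unbounded and carries $z^P$. At a bend, $cz^m$ is replaced by a nontrivial term of $cz^mf^{|\pr{\delta,m}|}$, where $f$ is the product of the wall functions at that point. By Lemma~\ref{le:general} all segments lie on free lines. The \emph{theta function} $\theta_{P,Q}$ is the sum of the final monomials of all such broken lines.

We use the standard invariance of these objects under passage to the asymptotic diagram.

\begin{fact}[{\cite[\S1]{GPS}, \cite[\S3]{Man}}]\label{fact:perturb}
Suppose that the initial walls pass through the origin. Factor their functions, translate the hyperplane of each factor, and complete.
\begin{enumerate}[label=(\roman*)]
\item Fix a general $Q$ for the original diagram. If the translations are small, then the new theta functions at general points near $Q$ equal the old ones at $Q$.
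\item In a plane, the function on an added ray of the old diagram is the product of the functions on all parallel added rays of the new one.
\end{enumerate}
\end{fact}

For $x$ on a regular line with primitive direction $\delta$, let $f_\delta(x)$ be the product of the functions on the walls containing $x+\epsilon\delta$ for small $\epsilon>0$. Let $f_\delta^{\rm in}(x)$ be the contribution of the initial walls.

\begin{lem}\label{le:flow}
We have
$$f_\delta(x)=f^{\rm in}_\delta(x)\prod_{x'}g_{x',\delta},$$
where $x'$ runs over the points of $x+\RR_{>0}\delta$ for which $\Ann(x')$ is a nondegenerate plane. Here $g_{x',\delta}$ is the function on the added ray $-\RR_{\ge0}\delta$ when we complete, inside that plane, the lines $\RR\delta'$ carrying the functions $f_{\delta'}(x')$.
\end{lem}
\begin{proof}
Near a point $x'$ of the ray, all walls are cut out by forms in $\Ann(x')$. If $\Ann(x')\cap M^+\subset\QQ\delta$, these walls lie in one hyperplane, and by consistency the function does not change at $x'$. Otherwise $\Ann(x')$ is a nondegenerate plane by Lemma~\ref{le:general}. Near $x'$ the diagram is then pulled back from a consistent diagram in that plane, whose rays $\RR_{\ge0}\delta'$ carry $f_{\delta'}(x')$. By uniqueness of completions, the ray $-\RR_{\ge0}\delta$ carries $f_\delta(x')g_{x',\delta}$. Far along $x+\RR_{>0}\delta$ only initial walls remain.
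\end{proof}

\section{From flags to equations}\label{sec:equations}

Fix $T$ of shape $\lambda$ and $u\in S_n$ of length $d(\lambda)$; for other lengths $h_{T,u}=0$. Put $v=u^{-1}w_\circ$ and $\ell=\ell(v)=\dim V_T$. If $\ell=0$ then $N=0$ and $h_{T,u}=1$, so we assume $\ell>0$. Fix the lexicographically first reduced word $(i_1,\dots,i_\ell)$ for $v$, and extend it to one for $w_\circ$.

By Kleiman's transversality theorem \cite{Kl}, for general $N\in\mc O_\lambda$ we have
\begin{equation}\label{eq:kleiman}
h_{T,u}=\#\big(\mc B_T^\circ\cap Bv^{-1}B/B\big).
\end{equation}

\subsection{Orders of vanishing}
Put $\tau=1/t$. We write $\ord$ for the order of vanishing at $\tau=0$, and call a matrix or vector \emph{integral} if its entries lie in $\CC[[\tau]]$.

\begin{defn}
Let $b_T$ be the upper triangular matrix with
$$\Delta_{[j-r+1,j]}(b_T)=\tau^{\mu_1^{(j)}+\dots+\mu_r^{(j)}}\qquad(1\le r\le j\le n),$$
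and put $p_I=\ord\Delta_I(b_T)$.
\end{defn}
By Fact~\ref{fact:minors}(ii), each $p_I$ is computable in polynomial time, and each $\Delta_I(b_T)$ has positive coefficients. Note that $p_{[r]}=r$.

\begin{lem}\label{le:ldu}
Reverse the columns of the top left $j\times j$ corner of $b_T$. The result factors as $LDU$, where $L$ and $U$ are integral and lower and upper unitriangular, and $D$ is diagonal with orders $\mu_1^{(j)},\dots,\mu_j^{(j)}$.
\end{lem}
\begin{proof}
The entries of $L$ and $U$ are ratios of minors. So it suffices to show that the leading $r\times r$ minor has least order among all $r\times r$ minors. Write $\mu=\mu^{(j)}$ and $\mu'=\mu^{(j-1)}$. By induction on $j$, integral unitriangular operations bring the matrix to a first column $(f_1,\dots,f_j)$ followed by $\operatorname{diag}(g_1,\dots,g_{j-1})$ above a zero row, with $\ord g_i=\mu_i'$. They change neither the leading minors nor the least orders.

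The leading minor is now $\pm f_rg_1\cdots g_{r-1}$, so
$$\ord f_r=\mu_1+\dots+\mu_r-\mu'_1-\dots-\mu'_{r-1}.$$
By interlacing, $\ord f_i$ weakly increases with $i$ and $\ord f_i-\mu_i'$ weakly decreases. Every nonzero $r\times r$ minor is, up to sign, a product of $r$ distinct $g$'s, or a product of $f_i$ with $r-1$ distinct $g$'s other than $g_i$. In the first case we use $\mu'_i\ge\mu_i$. In the second we use the first monotonicity if $i\ge r$, and the second if $i<r$.
\end{proof}

Write $I'\le I$ if $|I'|=|I|$ and the sorted entries compare termwise.

\begin{lem}\label{le:orders}
For general $(g,S)\in\GL_n\times V_T$ we have $\ord\Delta_I(g(\tau-S))=p_I$. If $I'\le I$ then $p_{I'}\ge p_I$. The orders of the chamber minors of $b_T$, for any one word, determine $T$.
\end{lem}
\begin{proof}
Let $p'_I$ be the general order. As $V_T$ is $B$-stable, $p'_I$ is the least order of a minor of $\tau-S$, over all $S\in V_T$, all row sets, and all column sets $I'\le I$. In particular $p'_I$ is monotone in $I$. The first $j$ columns of $\tau-S$ have Smith exponents $\mu^{(j)}$, so $p'_I=p_I$ for intervals. Fact~\ref{fact:minors}(ii) then gives $p'_I\ge p_I$ for all $I$.

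By Lemma~\ref{le:ldu}, $b_T$ is integral and its corners have Smith exponents $\mu^{(j)}$. Its diagonal entries equal $\tau$. Subtracting integral multiples of lower rows from higher ones therefore brings it to the form $\tau-S$ with $S\in V_T$. Hence $p_I\ge p_I'$. The last claim follows from Fact~\ref{fact:minors}(i) and the positivity of the minors of $b_T$.
\end{proof}

Let $n_k$ be the order of \eqref{eq:ansatz} at $g=b_T$, and let $\xi_r$ be the wedge product of the first $r$ standard basis vectors.

\begin{lem}\label{le:bound}
We have $n_k\ge0$. Suppose that $y=y_{i_1}(a_1)\cdots y_{i_\ell}(a_\ell)$ with $\ord a_k=n_k$, and that $D$ is diagonal with orders $\mu^{(n)}$. Then $\tau^rD^{-1}y^{-1}\xi_r$ is integral for all $r$.
\end{lem}
\begin{proof}
Write $b_Tw_\circ=LD'U$ as in Lemma~\ref{le:ldu}. By Fact~\ref{fact:minors}(iii), $L=\prod_k y_{i_k}(\hat a_k)$ over the whole word for $w_\circ$, where $\hat a_k$ has order $n_k$ and positive leading coefficient. The entry $L_{i+1,i}=\sum_{i_k=i}\hat a_k$ is integral, so $n_k\ge0$.

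Next, $\tau^rD'^{-1}L^{-1}\xi_r=\tau^rUw_\circ b_T^{-1}\xi_r=Uw_\circ\xi_r$ is integral. Each coordinate of $L^{-1}\xi_r$ is a polynomial in the $\hat a_k$ whose coefficients all have the same sign. So leading terms do not cancel, and each monomial separately satisfies the required bound. The coordinates of $y^{-1}\xi_r$ are sums of those monomials which involve only indices $k\le\ell$.
\end{proof}

\subsection{Coordinates on the orbit}
Put $\nu_r=r-p_{[n-r+1,n]}=r-(\lambda_{n-r+1}+\dots+\lambda_n)$, so that $\nu_1+\dots+\nu_{n-1}=\ell$. For general $N\in\mc O_\lambda$ consider the Gauss decomposition
$$1-tN=L(t)D(t)U(t).$$

\begin{lem}\label{le:orbit}
For general $N$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item The polynomial $\Delta_{[r]}(1-tN)$ has degree $\nu_r$, and the roots $\sigma_1,\dots,\sigma_\ell$ of all these polynomials are distinct. The matrices $L$ and $U$ are integral, and $\tau D$ has orders $\mu^{(n)}$.
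\item Let $\sigma_j$ be a root of $\Delta_{[r]}$, and put $c_j=\Res_{\sigma_j}L_{r+1,r}$. Then $L\,y_r(-c_j/(t-\sigma_j))$ is regular at $\sigma_j$.
\item The point $(\sigma,c)$ is general in $\CC^{2\ell}$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $N_0\in\mc O_\lambda$, and consider $g(1-tN_0)g'$ for general $g,g'$. Multiplying $g$ on the left by $\mc U^-$ and $g'$ on the right by $B$ only rescales the leading minors, and lets us assume $g'=g^{-1}$. The leading $r\times r$ minor has the largest degree of any $r\times r$ minor of $1-tN_0$, which is $\nu_r$. The map $(g,t)\mapsto g(1-tN_0)g'$ is smooth and $\prod_r\Delta_{[r]}$ is squarefree, so generic smoothness makes the roots distinct. This proves (i).

Near $\sigma_j$ there is a regular block Gauss decomposition with a single $2\times2$ block in rows $r,r+1$. Decomposing this block writes $L$ as a regular matrix times $y_r(L_{r+1,r})$, which gives (ii).

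Suppose that $N$ and $N'$ have the same data $(\sigma,c)$. By (i) and (ii), $L'L^{-1}$ is regular on $\mathbb P^1$. It equals $1$ at $t=0$, so $L=L'$. Also $D=D'$, since the leading minors have the same roots and constant terms. Thus $(1-tN')^{-1}(1-tN)=U'^{-1}U$ is both polynomial in $t$ and integral, and so $N=N'$. As $\dim\mc O_\lambda=2\ell$, we get (iii).
\end{proof}

\subsection{The equations}
For $k\in[\ell]$, let $k^+$ be the next index in $[\ell]$ with the same letter $i_k$, or $\infty$ if there is none. Let $K=\{k:k^+<\infty\}$ and $M=\ZZ^\ell$. Define a basis $e_1,\dots,e_\ell$ of $M$ and a unimodular form by
$$(e_k)_j=\begin{cases}-1&j\in\{k,k^+\},\\ 1&k<j<k^+\text{ and }|i_j-i_k|=1,\\0&\text{otherwise,}\end{cases}\qquad\quad \pr{e_k,x}=x_k-x_{k^+},$$
where $x_\infty=0$. Thus $(e_k)_j$ is the exponent of $\Delta_{I_k}$ in the expression \eqref{eq:ansatz} for $a_j$.

Let $k\in K$. Then $\pr{e_k,e_l}$ is $1$ if $l=k^+$, or if $|i_k-i_l|=1$ and $l<k<l^+<k^+$. It is $-1$ in the cases obtained by exchanging $k$ and $l$, and is $0$ otherwise. In each case $\pr{e_l,e_k}$ has the opposite value, so \eqref{eq:skew} holds.

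Put $d_k=|I_k|-p_{I_k}\ge0$ and $P_0=(n_1,\dots,n_\ell)$. Taking orders in \eqref{eq:ansatz} gives
\begin{equation}\label{eq:balance0}
P_0+\sum_{k=1}^\ell d_ke_k=0.
\end{equation}

\begin{defn}
The pair $(T,u)$ is \emph{admissible} if $r-p_{v[r]}=\nu_r$ for all $r$.
\end{defn}

Suppose that $(T,u)$ is admissible. If $\sigma_j$ is a root of $\Delta_{[r]}(1-tN)$, then $r$ occurs in the word for $v$. Let $k_j$ be its last occurrence, and put $P_j=e_{k_j}$. For $k\notin K$ put $A_k=\prod_{k_j=k}(t-\sigma_j)$, which has degree $d_k$.

Our unknowns are a point $C\in(\CC^*)^\ell$ and monic polynomials $A_k$ of degree $d_k$ for $k\in K$. They define rational functions
$$a_j(t)=C_j\prod_{k=1}^\ell A_k(t)^{(e_k)_j},$$
with $\ord a_j=n_j$ by \eqref{eq:balance0}. Let $Z$ be the scheme on which $A_1,\dots,A_\ell$ are pairwise coprime and
\begin{align}
1+a_k/a_{k^+}&\equiv0\pmod{A_k}&&(k\in K),\label{eq:B1}\\
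\Res_{\sigma_j}a_{k_j}&=c_j&&(j\in[\ell]).\label{eq:B2}
\end{align}
Note that $a_k/a_{k^+}$ does not involve $A_k$.

\begin{prop}\label{pr:bethe}
If $(T,u)$ is not admissible then $h_{T,u}=0$. If it is admissible, then for general $(\sigma,c)$ the scheme $Z$ consists of $h_{T,u}$ reduced points.
\end{prop}
\begin{proof}
We first show that flags give solutions. Suppose $h_{T,u}\ne0$. The pairs $(N,F)$ with $F\in\mc B_T^\circ\cap Bv^{-1}B/B$ are the pairs $(fSf^{-1},fB)$ with $f\in Bv^{-1}$ and $S\in V_T$. They form an irreducible variety of dimension $2\ell$ which dominates $\mc O_\lambda$. So the flags in \eqref{eq:kleiman} give general pairs.

Put $g=(1-tN)f=f(1-tS)$. Since $\mc U^-Bv^{-1}$ is dense in $\GL_n$, Lemma~\ref{le:orders} shows that $\Delta_I(g)$ has degree $|I|-p_I$. As in Lemma~\ref{le:orbit}, the polynomials $\Delta_{I_k}(g)$ have simple roots and are pairwise coprime. As $fv\in B$, the minor $\Delta_{v[r]}(g)$ is a scalar multiple of $\Delta_{[r]}(1-tN)$. Hence $(T,u)$ is admissible.

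Now apply Fact~\ref{fact:minors}(iii) to $g$. Here $L_0$ is constant because $gB=F$, and $L_\ell=L$. Thus
\begin{equation}\label{eq:factor}
L(t)=L_0\,y_{i_1}(a_1)\cdots y_{i_\ell}(a_\ell),
\end{equation}
where the $a_j$ have the required form with $A_k$ proportional to $\Delta_{I_k}(g)$. The sum $\sum_{i_k=r}a_k$ differs from $L_{r+1,r}$ by a constant. Comparing poles gives \eqref{eq:B1} and \eqref{eq:B2}. The solution determines $L_0$, and hence $F$.

Conversely, suppose that $(T,u)$ is admissible. Take any point of $Z$, and put $y=\prod_{k\le\ell} y_{i_k}(a_k)$. We claim that $H=Ly^{-1}$ is regular on $\mathbb P^1$. At a root of $A_k$, only $a_k$ and $a_{k^+}$ have poles. Move the factor $y_{i_k}(a_k)$ to the right, until it meets $y_{i_k}(a_{k^+})$ or reaches the end. It commutes with each factor it passes, except when $|i_j-i_k|=1$. In that case the conjugate of $y_{i_j}(a_j)$ has off-diagonal entries $a_j$ and $\pm a_ja_k$, which are regular because $A_k$ divides $a_j$. If $k\in K$, then $a_k+a_{k^+}$ is regular by \eqref{eq:B1}, so $y$ and $L$ are both regular. If $k\notin K$, the poles cancel by \eqref{eq:B2} and Lemma~\ref{le:orbit}(ii). At $t=\infty$ we use $n_k\ge0$. Thus $H$ is constant.

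The vector
$$(1-tN)^{-1}H\xi_r=U^{-1}\,\tau^r(\tau D)^{-1}y^{-1}\xi_r$$
is polynomial in $t$, and is integral by Lemma~\ref{le:bound}. So it is constant, and $N$ preserves the flag $F=HB$. Since $H^{-1}(1-tN)\in BvB$ for general $t$ and $1-tN$ fixes $F$, we get $F\in Bv^{-1}B/B$.

Now $F\in\mc B^\circ_{T'}$ for some $T'$, and $(T',u)$ is admissible by the first part. By \eqref{eq:factor} and Fact~\ref{fact:minors}(iv), the solution attached to $F$ is the one we started from. So $T$ and $T'$ have the same $P_0$, and by \eqref{eq:balance0} the same $p_{I_k}$ for $k\le\ell$. For $k>\ell$ we have $I_k\ge v[i_k]$, so monotonicity and admissibility give $p_{I_k}=i_k-\nu_{i_k}$ for both tableaux. Hence $T'=T$ by Lemma~\ref{le:orders}. This establishes the bijection.

For reducedness, let $\sigma$ vary and let $\mc Z$ be the scheme defined by \eqref{eq:B1} alone. Then $Z$ is a general fiber of the map $(\sigma,c):\mc Z\to\CC^{2\ell}$. Its points are general members of the $2\ell$-dimensional family coming from pairs $(N,F)$. By generic smoothness, it suffices to show that $\mc Z$ has tangent spaces of dimension $2\ell$ at these points.

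All roots are simple there. Identify a tangent vector with the $M\otimes\CC$-valued rational function $\eta=(\dot a_j/a_j)_j$. At a root $t_0$ of $A_k$ it has polar part $-\dot t_0\,e_k/(t-t_0)$, and it has no other poles. If $k\in K$, then \eqref{eq:B1} imposes the single condition
$$\pr{e_k,\eta}(t_0)+\dot t_0\,\big(\log(a_k/a_{k^+})\big)'(t_0)=0.$$
So the tangent space is $H^0(\mathbb P^1,\mc E)$ for a vector bundle $\mc E$ of rank $\ell$ and degree $\sum_{k\notin K}d_k=\ell$. By Fact~\ref{fact:minors}(i), the values $a_j(0)$ vary independently in our family. Hence $\mc E$ is generated by global sections at $t=0$, so it has no negative summand, and $h^0(\mc E)=2\ell$.
\end{proof}

\begin{eg}\label{eg:one}
Let $T$ have rows $12$ and $34$, so that $T$ is not Richardson, and let $u=1423$. Then $v=2431=s_1s_2s_3s_2$. The sets $I_k$ are $2,\,23,\,234,\,24$, with orders $0,1,2,0$. So $(d_k)=(1,1,1,2)$ and $\nu=(1,2,1)$, and the pair is admissible. We have $K=\{2\}$, $P_0=(1,0,0,1)$ and $(P_1,\dots,P_4)=(e_1,e_3,e_4,e_4)$.
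\end{eg}

\section{Counting the solutions}\label{sec:trees}

Assume that $(T,u)$ is admissible. Let $\mathfrak D$ be the completion of the walls $\pr{e_k,x}=0$, $k\in K$, with functions $1+z^{e_k}$. Fix real numbers $\rho_1,\dots,\rho_\ell$ that are linearly independent over $\QQ$. Given linearly independent vectors $\mathbf m=(m_1,\dots,m_\ell)$ in $M$, put $m_0=-(m_1+\dots+m_\ell)$, and define a general point $Q(\mathbf m)$ by $\pr{m_j,Q(\mathbf m)}=\rho_j$ for $j\in[\ell]$. The goal of this section is the following.

\begin{prop}\label{pr:theta}
With theta functions computed in $\mathfrak D$, we have
\begin{equation}\label{eq:theta}
h_{T,u}=\sum_{\mathbf m}|\det\mathbf m|\,\prod_{j=0}^\ell\,[z^{m_j}]\,\theta_{P_j,Q(\mathbf m)}.
\end{equation}
\end{prop}

By \eqref{eq:balance0}, the bends in any term add up to $\sum_{k\in K}d_ke_k$. So the sum is finite, and only degrees up to $n\ell$ matter.

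\subsection{Trees}
Fix a general $\sigma$. A \emph{configuration} $R$ is a finite set of particles $\alpha$, each with a color $k(\alpha)\in K$ and a weight $q_\alpha\ge1$, such that the total weight of color $k$ is $d_k$. Put $\gamma_\alpha=q_\alpha e_{k(\alpha)}$. Let $Y_R$ be the smooth affine variety of tuples $(C,(t_\alpha))$ with $t_\alpha\ne\sigma_j$, and with $t_\alpha\neq t_\beta$ when the colors differ. In vector notation, set
$$a(t)=C\prod_{j=1}^\ell(t-\sigma_j)^{P_j}\prod_{\alpha\in R}(t-t_\alpha)^{\gamma_\alpha}.$$
Define $\Phi_R:Y_R\to(\CC^*)^R\times(\CC^*)^\ell$ by
$$\kappa_\alpha=(a_{k(\alpha)}/a_{k(\alpha)^+})(t_\alpha),\qquad c_j=\Res_{\sigma_j}a_{k_j}.$$
Its source and target have the same dimension.

Consider a point of $Y_R$ over a field with a valuation that is trivial on $\CC$ and takes values in an ordered $\QQ$-vector space $\Gamma$. The closed discs of this field form a metric tree. Take the subtree spanned by the \emph{marked leaves} $\infty,\sigma_1,\dots,\sigma_\ell$ and the leaves $t_\alpha$, and root it at the unit disc. Label these leaves by $P_0,P_1,\dots,P_\ell$ and $\gamma_\alpha$ respectively. The labels sum to zero.

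Send each disc to the vector $x\in M\otimes\Gamma$ of Gauss valuations of $a_1,\dots,a_\ell$ on it, and let $Q$ be the image of the root. As we move away from the root along an edge, $x$ moves with velocity equal to the sum of the labels beyond that edge. We call this velocity the \emph{slope}. A \emph{twig} is the subtree beginning with an edge that has no marked leaf beyond it. The marked leaves lie in different branches at the root, and we write $m_0,\dots,m_\ell$ for the initial slopes of these branches.

\begin{lem}\label{le:balance}
For a twig of slope $\gamma$ attached at $x$, and for the branch containing $\sigma_j$, we have
\begin{equation}\label{eq:balance}
\pr{\gamma,x}=\sum_{\alpha\in\text{twig}}q_\alpha\val\kappa_\alpha,\qquad\quad
\pr{m_j,Q}=\val c_j+\sum_{\alpha\in\text{branch}}q_\alpha\val\kappa_\alpha.
\end{equation}
\end{lem}
\begin{proof}
Form the product of the $\kappa_\alpha^{q_\alpha}$, together with $c_j$ in the second case. By \eqref{eq:skew}, the differences between two leaves of the subtree cancel up to sign. The difference between a leaf inside and a finite leaf $t'$ outside has the Gauss valuation of $t-t'$ on the disc of attachment. Finally, the inside leaves contribute a multiple of $\gamma$ to $x$, which $\pr{\gamma,\cdot}$ kills, and in the second case they contribute nothing to $Q$.
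\end{proof}

\subsection{Separating the roots}
Equations \eqref{eq:B1} ask that all $\kappa_\alpha$ equal $-1$. We show that no solutions escape at this special value.

\begin{lem}\label{le:proper}
For general $c$, the map $\Phi_R$ is finite over a neighborhood of $(-1,\dots,-1;c)$. Hence its fiber there has length $\deg\Phi_R$.
\end{lem}
\begin{proof}
Suppose not, and let $\Bbbk$ be the algebraic closure of $\CC(c_1,\dots,c_\ell)$. As $\Phi_R$ is affine, it fails to be proper. So there is a point of $Y_R$ over $\Bbbk((\epsilon))$ which has no limit in $Y_R$, but whose image tends to $(-1,\dots,-1;c)$. Give $\Bbbk$ a valuation with value group $\Gamma_1=\sum_j\QQ\rho_j$ and $\val c_j=\rho_j$. Compose it with the $\epsilon$-adic valuation, so that $\Gamma=\QQ\times\Gamma_1$, ordered lexicographically. Call an element of $\Gamma$ \emph{small} if it lies in $\Gamma_1$, and take $\Gamma_0=0$.

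All $\val\kappa_\alpha$ vanish, so \eqref{eq:balance} gives $\pr{m_j,Q}=\rho_j$. Thus $m_1,\dots,m_\ell$ are independent, and $Q$ is general and has small coordinates. In particular no twig is attached at the root. Descending from the root, \eqref{eq:balance} and Lemma~\ref{le:general} show that the edges leading to marked leaves lie on free lines, and that the edges of twigs lie on regular lines.

Call a vertex other than the root \emph{transverse} if the slope of some twig attached there is not in the annihilator of the incoming line. This includes all vertices on the paths to marked leaves. The position of a transverse vertex is determined from the incoming line by one equation $\pr{\gamma,x}=0$. So by induction it has small coordinates. At any other vertex, all outgoing slopes are positive multiples of the incoming one, and the tree continues along the same line in the same direction. It follows that every transverse vertex is at a small distance from the root.

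A vertex of a twig with two colors beyond it is transverse or has a transverse descendant. Indeed, parallel slopes involve the same colors, while a leaf has only one. So every vertex that separates two particles of different colors, or a particle from a marked leaf, is at a small distance from the root.

Hence $C_j$, $t_\alpha-\sigma_j$, and $t_\alpha-t_\beta$ for different colors all have small valuation, that is, $\epsilon$-adic order zero. These functions and their inverses generate $\CC[Y_R]$. So our point has a limit in $Y_R$, a contradiction. The last claim holds because a finite map between smooth varieties of the same dimension is flat.
\end{proof}

\begin{lem}\label{le:sieve}
Summing over isomorphism classes of configurations, we have
$$h_{T,u}=\sum_R\frac{\deg\Phi_R}{|\operatorname{Aut}R|}\prod_{\alpha\in R}\frac{(-1)^{q_\alpha-1}}{q_\alpha}.$$
\end{lem}
\begin{proof}
By Proposition~\ref{pr:bethe}, $h_{T,u}$ is the length of $Z$. Ordering the roots of each $A_k$, $k\in K$, multiplies this length by $\prod_{k\in K}d_k!$. Put $f=1+a_k/a_{k^+}$, and let $t_1,\dots,t_{d_k}$ be the roots of $A_k$. Then \eqref{eq:B1} becomes the vanishing of the divided differences $f[t_1,\dots,t_j]$ for $j\le d_k$. Modulo the first $j-1$ of these, Newton's formula gives
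$$f(t_j)=f[t_1,\dots,t_j]\prod_{i<j}(t_j-t_i).$$
Intersection multiplicities are additive in each equation. So the count with $f[t_1,\dots,t_j]=0$ equals the count with $f(t_j)=0$, minus the sum over $i<j$ of the counts with $t_j=t_i$. Make this replacement for $j=d_k,\dots,1$ and for every $k$. Each system that occurs has finitely many solutions by Lemma~\ref{le:proper}, since its solutions satisfy $f(t_j)=0$ for all $j$.

In the end the roots are merged into blocks, with one equation $f=0$ for each block. This system is the fiber of $\Phi_R$ in Lemma~\ref{le:proper}, where the weights $q_\alpha$ are the block sizes. A given set partition arises $\prod_\alpha(q_\alpha-1)!$ times, with sign $\prod_\alpha(-1)^{q_\alpha-1}$. The number of set partitions of type $R$ is $\prod_{k\in K} d_k!/(|\operatorname{Aut}R|\prod_\alpha q_\alpha!)$, and the formula follows.
\end{proof}

\subsection{Degrees and theta functions}
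Choose real numbers $\varepsilon_\alpha$ very close to $0$ such that the $\varepsilon_\alpha$ and $\rho_j$ are jointly independent over $\QQ$. Call a tree \emph{simple} if the root has only the $\ell+1$ branches containing marked leaves, and all other internal vertices are trivalent. At each such vertex $\pi$, let $m_\pi$ be the incoming slope and $\gamma_\pi$ the slope of a twig attached there.

\begin{lem}\label{le:degree}
We have
$$\Big(\prod_\alpha q_\alpha\Big)\deg\Phi_R=\sum|\det\mathbf m|\prod_\pi|\pr{\gamma_\pi,m_\pi}|.$$
The sum is over simple trees, with a root position $Q\in M\otimes\RR$ and positive edge lengths, that satisfy \eqref{eq:balance} for $\val\kappa_\alpha=\varepsilon_\alpha$ and $\val c_j=\rho_j$.
\end{lem}
\begin{proof}
These values define a monomial valuation on $\CC(\kappa,c)$ with residue field $\CC$. In characteristic zero there is no defect, so $\deg\Phi_R$ is the sum of the ramification indices of its extensions to $\CC(Y_R)$.

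For any extension, the $\ell+|R|$ independent numbers $\varepsilon_\alpha,\rho_j$ are integer combinations of the coordinates of $Q$ and the lengths of the bounded edges. There are at most $|R|$ bounded edges, with equality only for simple trees. So the tree is simple, and these coordinates and lengths are independent.

Given a simple tree, choose a representative leaf in each subtree, recursively from those of its two children and preferring a marked leaf. To each vertex $\pi$ attach the difference of the representatives of its children, reading $t_\alpha-\infty$ as $t_\alpha$. Together with $C$ these differences are coordinates on $Y_R$. Their valuations are related to $Q$ and the edge lengths by a unimodular transformation. Thus each tree in the sum comes from exactly one extension, namely the monomial valuation in these coordinates. Its ramification index is the absolute determinant of the map
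$$(Q,\text{lengths})\longmapsto(\val\kappa_\alpha,\val c_j).$$

Multiply the row of $\kappa_\alpha$ by $q_\alpha$. Then pass, by unimodular row operations, to the $\ell$ branch equations in \eqref{eq:balance} and the twig equation for each $\gamma_\pi$. List the edges from the root outward. The matrix is now block triangular, with one block of determinant $\pm\det\mathbf m$ and diagonal entries $\pr{\gamma_\pi,m_\pi}$. If $\Phi_R$ is not dominant, the same construction shows that there are no trees, and both sides vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:theta}]
Replace the initial functions of $\mathfrak D$ by $\exp\big(\sum_{q\ge1}q\,\chi_{k,q}z^{qe_k}\big)$, with indeterminates $\chi_{k,q}$. The right side of \eqref{eq:theta} becomes a polynomial $\Theta(\chi)$, whose monomials are indexed by configurations.

Fix $R$, and take variables $\zeta_\alpha$ with $\zeta_\alpha^2=0$. Substitute for $\chi_{k,q}$ the sum of the $\zeta_\alpha$ of color $k$ and weight $q$. The coefficient of $\prod_\alpha\zeta_\alpha$ in $\Theta$ is then the derivative $\partial_R\Theta=\prod_\alpha(\partial/\partial\chi_{k(\alpha),q_\alpha})\,\Theta$. The initial functions factor into the terms $1+q_\alpha\zeta_\alpha z^{\gamma_\alpha}$. Move each of these to the hyperplane $\pr{e_{k(\alpha)},x}=\varepsilon_\alpha$. By Fact~\ref{fact:perturb}(i) this does not change the theta functions near $Q(\mathbf m)$.

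For $S\subset R$ write $\zeta_S=\prod_{\alpha\in S}\zeta_\alpha$ and $\gamma_S=\sum_{\alpha\in S}\gamma_\alpha$. By Lemma~\ref{le:flow} and induction, a wall term containing $\zeta_S$ lies on the hyperplane $\pr{\gamma_S,x}=\sum_{\alpha\in S}q_\alpha\varepsilon_\alpha$. If several disjoint sets satisfy these equations at $x$, then their vectors $\gamma_S$ are independent in $\Ann(x)$, because the $\varepsilon_\alpha$ are independent. So by Lemma~\ref{le:general}, each bend of a broken line uses one set, and each collision in Lemma~\ref{le:flow} combines exactly two.

Say that a wall term has \emph{strength} $w$ if it acts by $z^m\mapsto z^m(1+w\pr{\gamma_S,m}\zeta_Sz^{\gamma_S})$. The initial terms have strength $1$. A collision of two terms produces their commutator, of strength $ww'|\pr{\gamma_S,\gamma_{S'}}|$. A bend multiplies a broken line by $w|\pr{\gamma_S,m}|$. Therefore the coefficient of $\zeta_Sz^m$ in $\theta_{P_j,Q}$ is the sum of $\prod_\pi|\pr{\gamma_\pi,m_\pi}|$ over the trivalent branches at $Q$ that have slope $m$, carry the $j$th marked leaf and the particles $S$, and satisfy the twig equations in \eqref{eq:balance}.

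For given $\mathbf m$ and a given distribution of the particles among the branches, the branch equations in \eqref{eq:balance} determine a general point $Q$ close to $Q(\mathbf m)$. Summing over these choices, Lemma~\ref{le:degree} gives $\partial_R\Theta=\big(\prod_\alpha q_\alpha\big)\deg\Phi_R$. By Taylor's formula,
$$\Theta(\chi)=\sum_R\frac{\deg\Phi_R}{|\operatorname{Aut}R|}\prod_{\alpha\in R}q_\alpha\,\chi_{k(\alpha),q_\alpha}.$$
Now set $\chi_{k,q}=(-1)^{q-1}/q^2$. The initial functions become $1+z^{e_k}$, and the right side becomes $h_{T,u}$ by Lemma~\ref{le:sieve}.
\end{proof}

\begin{eg}
In Example~\ref{eg:one} the only wall is $\pr{e_2,x}=0$, and exactly one bend by $e_2$ is needed. Independence of $\mathbf m$ forces $\{m_3,m_4\}=\{e_4,e_4+e_2\}$, and then $|\det\mathbf m|=1$. As $\pr{e_2,e_4}=1$, the bend occurs if and only if $\pr{e_2,Q}<0$. The two choices give $\pr{e_2,Q}=\pm(\rho_3-\rho_4)$, so exactly one contributes and $h_{T,1423}=1$.
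\end{eg}

\section{The counting rule}\label{sec:rule}

It remains to count the terms of the wall functions of $\mathfrak D$ without constructing $\mathfrak D$.

\subsection{Collisions and histories}
A \emph{collision} is a multiset $\varpi=\{\gamma_1,\dots,\gamma_r\}$ of elements of $M^+$ that spans a nondegenerate plane. In that plane, put the function $1+\sum_{k\ge1}\phi_{k\delta}z^{k\delta}$ on each line $\RR\delta$ with $\delta\in M^+$ primitive, where the $\phi$'s are indeterminates, and complete. Let $G(\varpi)$ be the coefficient of $\phi_{\gamma_1}\cdots\phi_{\gamma_r}z^{\gamma_1+\dots+\gamma_r}$ on the added ray in the direction $-(\gamma_1+\dots+\gamma_r)$. Lines that contain no $\gamma_i$ may be omitted. Every nonconstant monomial on an added ray comes from a collision, since a single line is already consistent.

\begin{defn}\label{de:history}
Let $x$ lie on a regular line with primitive direction $\delta$. A \emph{history} at $(x,\delta)$ consists, recursively, of the following.
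\begin{enumerate}
\item A term of $f_\delta^{\rm in}(x)$, possibly the constant term.
\item A finite set of points $x'\in x+\RR_{>0}\delta$, each with a collision $\varpi\subset\Ann(x')$ whose sum is a multiple of $\delta$.
\item For each element $\gamma$ of each such $\varpi$, listed in lexicographic order with repetitions, a history with exponent $\gamma$ at $x'$, in the direction of $\gamma$.
\end{enumerate}
The \emph{exponent} of a history is the exponent of the term in (1) plus the sums of the collisions in (2). Its \emph{leaves} are the nonconstant initial terms that occur in it at any depth.
\end{defn}

Expanding Lemma~\ref{le:flow} repeatedly gives
\begin{equation}\label{eq:history}
f_\delta(x)=\sum_{\text{histories}}\ \prod_{\text{collisions}}G(\varpi)\prod_{\text{leaves}}(\text{initial term}).
\end{equation}
Each element of a collision has at least one leaf beneath it. So a history with $r\ge1$ leaves satisfies
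\begin{equation}\label{eq:size}
\sum_{\text{collisions}}(|\varpi|-1)\le r-1.
\end{equation}
The same bound holds for a product of histories with $r$ leaves in total.

The following theorem evaluates collisions of two lines.

\begin{thm}[Burcroff--Lee--Mou \cite{BLM}]\label{th:blm}
In $\ZZ^2$ with its standard skew form, complete the two coordinate axes carrying the functions $1+\sum_k\phi_kz_1^k$ and $1+\sum_k\phi'_kz_2^k$. For $a,b>0$, the coefficient of $z_1^az_2^b$ on the added ray $-\RR_{\ge0}(a,b)$ is the sum of the weights of the tight gradings with totals $(a,b)$.
\end{thm}

We use only the following features of their definition. A \emph{tight grading} is a labeling by nonnegative integers of the edges of an explicit maximal Dyck path with $O(a+b)$ edges. The labels sum to $a$ on the edges of one orientation and to $b$ on the others. Its weight is the product of the $\phi_k$ over the nonzero labels $k$ of the first kind and the $\phi_k'$ over those of the second. Tightness is a condition on pairs of edges that compares sums of labels with numbers of edges along subpaths, so it can be checked in polynomial time.

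\begin{lem}\label{le:collision}
The number $G(\varpi)$ counts a set of \emph{certificates} whose size and verification time are polynomial in $\ell$ and the total degree of $\varpi$.
\end{lem}
\begin{proof}
First suppose that $\varpi$ lies on two lines, with primitive directions $\delta_1,\delta_2$, and put $s=|\pr{\delta_1,\delta_2}|$. The substitution $z_i=z^{\delta_i/s}$ identifies our diagram with that of Theorem~\ref{th:blm}, with initial functions that are series in $z_1^s$ and $z_2^s$. For coprime $a,b$, let $f$ be the function which that theorem puts on the ray $-\RR_{\geq0}(a,b)$. It acts with exponent $\pr{a\delta_1+b\delta_2,\cdot}$. If $a\delta_1+b\delta_2$ is $\iota$ times a primitive vector of $M$, then the function in our normalization is $f^\iota$. A certificate is therefore an $\iota$-tuple of tight gradings, with empty entries allowed, whose weights multiply to the monomial of $\varpi$. The numbers $s$ and $\iota$ are polynomially bounded.

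Now suppose that $\varpi$ has $r$ elements and lies on at least three lines. Translate the lexicographically first of them to $\pr{\delta_1,x}=1$, and complete. By Fact~\ref{fact:perturb}(ii), the function we want is $\prod_{x'}g_{x',\delta}$, taken over all points $x'$ of the plane. Expand it as in \eqref{eq:history}. A certificate for $\varpi$ is a set of points with collisions and histories as in (2) and (3) of Definition~\ref{de:history}, whose leaves form $\varpi$, together with a certificate for each collision $\varpi'$ that occurs.

We claim that $|\varpi'|<r$. Otherwise, by \eqref{eq:size}, $\varpi'$ is the only collision and each of its elements is a single leaf. Then all our lines pass through one point. This is impossible, since two of them meet only at the origin and the translated line misses it. So the recursion has depth at most $r$, and by \eqref{eq:size} there are fewer than $r$ collisions at each depth. Their total degrees never exceed that of $\varpi$.

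Finally, a term with exponent $\gamma$ lies on the line $\pr{\gamma,x}=b$, where $b\delta_1$ is the contribution to $\gamma$ of the translated line. So each collision point is the intersection of two lines with polynomially bounded integer coefficients. Listing points in lexicographic order gives each certificate a unique encoding, and all conditions are linear equations and inequalities.
\end{proof}

\subsection{The rule}
We can now say what $h_{T,u}$ counts. Represent a point of $M\otimes\sum_j\QQ\rho_j$ by its rational coefficients. Choose the $\rho_j$ positive and so rapidly decreasing that the finitely many comparisons below are all lexicographic.

\begin{thm}\label{th:rule}
Let $(T,u)$ be admissible. Then $h_{T,u}$ is the number of ways to choose the following data.
\begin{enumerate}
\item For each $j=0,\dots,\ell$, a possibly empty sequence of \emph{bends} in $M^+$, such that all the bends add up to $\sum_{k\in K}d_ke_k$. Let $m_j$ be $P_j$ plus its bends. We require that $\mathbf m=(m_1,\dots,m_\ell)$ be linearly independent.
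\item An integer between $1$ and $|\det\mathbf m|$.
\item For each $j$, a path that leaves $Q(\mathbf m)$ with velocity $m=m_j$ and processes its bends in order. For a bend $\gamma$, it must reach the hyperplane $\pr{\gamma,x}=0$ after a positive time, and it then replaces $m$ by $m-\gamma$.
\item For each bend $\gamma$, reached at the point $x$ with velocity $m$, a tuple of $|\pr{\delta,m}|$ histories at $(x,\delta)$ whose exponents add up to $\gamma$. Here $\delta$ is the primitive vector in the direction of $\gamma$. The initial function is $1+z^{e_k}$ in a direction $e_k$ with $k\in K$, and is $1$ in all other directions.
\item A certificate for each collision in these histories.
\end{enumerate}
These data have size polynomial in $n$ and can be verified in time polynomial in $n$.
\end{thm}
\begin{proof}
The paths in (3) are broken lines traced backward. By \eqref{eq:history} and Lemma~\ref{le:collision}, the choices in (4) and (5) at a bend are counted by $[z^\gamma]f_\delta(x)^{|\pr{\delta,m}|}$. So the total is the right side of \eqref{eq:theta}.

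We have $\ell\le\binom n2$, and all the histories together have $\sum_{k\in K}d_k\le n\ell$ leaves. This bounds the number of bends and, by \eqref{eq:size}, the number of collisions. It also bounds polynomially the entries of all slopes and the lengths of the tuples in (4). The point $Q(\mathbf m)$ is computed by Cramer's rule. Every later point is obtained from an earlier one $x$ as
$$x-\frac{\pr{\gamma,x}}{\pr{\gamma,m}}\,m,$$
where $m$ is the direction of travel, and $\gamma$ is the bend or an element of the collision not parallel to $m$. The denominator is nonzero by Lemma~\ref{le:general}, and each step adds $O(\log n)$ bits to each coefficient. We list the collisions on a ray in the order in which they are met, which makes the encoding unique. Verification then consists of polynomially many rational operations and comparisons, together with the checks of Lemma~\ref{le:collision}.
\end{proof}

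Admissibility and the vectors $e_k$ and $P_j$ are computable from $(T,u)$ in polynomial time. Together with Proposition~\ref{pr:bethe}, this proves that $h_{T,u}$ belongs to $\sP$.

\section{Hooks and hardness}\label{sec:hooks}

Computing Littlewood--Richardson coefficients $c^\gamma_{\alpha,\beta}$ from partitions written in unary is $\sP$-hard under polynomial-time Turing reductions. This was proved by Liu--Meng \cite[Corollary C.3]{LM}, and independently by Panova (see \cite[\S1.1]{HY}). The next proposition therefore completes the proof of Theorem~\ref{th:main}.

\begin{prop}
Let $\alpha,\beta,\gamma$ fit in a $k\times(m-k)$ rectangle, with $0<k<m$ and $|\alpha|+|\beta|=|\gamma|$. There are an explicit hook tableau $T$ and an explicit $u\in S_{4m+2}$ with $h_{T,u}=c^\gamma_{\alpha,\beta}$.
\end{prop}
\begin{proof}
Let $N$ act on $\CC^m\oplus J$, by zero on $\CC^m$ and by a single Jordan block of size $3m+2$ on $J$. Put $J_i=J\cap\ker N^i$. Let $Y$ be the set of flags such that, for some $W\in\operatorname{Gr}(k,m)$,
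$$F_{k+i}=W\oplus J_i\qquad(1\le i\le3m+1).$$
These flags are preserved by $N$, and $Y$ is a bundle over $\operatorname{Gr}(k,m)$ with fiber $\fl{k+1}\times\fl{m-k+1}$. Its dimension is $\binom{m+1}2=d(\lambda)$. So $Y=\mc B_T$, where $T$ is the hook with first row $1,k+2,k+3,\dots,k+3m+2$.

Let $u$ be the direct sum of five permutations. The first is the longest element of $S_{k+1}$, and the last is the longest element of $S_{m-k+1}$. The middle three are the Grassmannian permutations in $S_m$ with descent at $k$ whose shapes are $\alpha$, $\beta$, and the complement $\gamma^\vee$ of $\gamma$ in the rectangle. The Schubert polynomial $\mathfrak S_u$ is the product of the five shifted Schubert polynomials. On $Y$, the middle three restrict to $s_\alpha$, $s_\beta$ and $s_{\gamma^\vee}$ in the Chern roots of $W^*$, and the outer two integrate to $1$ on the fibers. Hence
$$h_{T,u}=\int_Y\mathfrak S_u=\int_{\operatorname{Gr}(k,m)}s_\alpha s_\beta s_{\gamma^\vee}=c^\gamma_{\alpha,\beta}.\qedhere$$
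\end{proof}

Since hook tableaux are Richardson \cite{KP}, the general problem is Turing equivalent to the special case treated in \cite{ST1}.

\section{Loose ends}\label{sec:ends}

Let $J_T(z_1,\dots,z_n)$ be the Joseph polynomial of $T$, the multidegree of the orbital variety $\overline{V_T}$. Spink--Tewari \cite[\S1]{ST2} ask for combinatorial expansions of these polynomials in positive roots.

\begin{cor}
The coefficients of $J_T$ as a polynomial in $z_1-z_2,\dots,z_{n-1}-z_n$ belong to $\sP$. So do the coefficients of the Schubert cycle expansion of $\sum_T[\mc B_T]$, the class of the whole reduced Springer fiber, with $\lambda$ given in unary.
\end{cor}
\begin{proof}
By \cite{ST2}, the coefficient of $\prod_i(z_i-z_{i+1})^{b_i}$ in $J_T$ is
$$\int_{\mc B_T}\prod_i(x_1+\dots+x_i)^{b_i}=\sum_uh_{T,u}\int_{X^u}\prod_i(x_1+\dots+x_i)^{b_i},$$
where the $x_i$ are the usual generators of $H^\bullet(\fl{n})$. By Monk's rule the last integral counts chains in Bruhat order. Both claims now follow from Theorem~\ref{th:main}, as $\sP$ is closed under products and under sums indexed by strings of polynomial length.
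\end{proof}

Our proof uses the linear pencil $1-tN$, and so is specific to type $A$. It also concerns only ordinary homology. We do not obtain a $\sP$ rule in other Lie types or in $K$-theory. Finally, the objects of Theorem~\ref{th:rule} are more intricate than those available for special tableaux, and we have not related them directly.

\begin{prob}
For a Richardson tableau $T$, find a bijection between the objects of Theorem~\ref{th:rule} and the chains in $k$-Bruhat order of \cite{ST1}.
\end{prob}

\end{document}
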